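\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{fullpage}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{Rotating boson stars with large mass and ergoregions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct smooth, stationary, axisymmetric and asymptotically flat solutions of the Einstein--Klein--Gordon equations with any winding number $\ell\ge1$ and any prescribed particle number $N\le c_0\ell/m^2$. Here $m$ is the mass of the field and $c_0$ is an absolute constant. The construction is not perturbative: we minimize Brill's expression for the total mass, and recover compactness by a dilation argument. The range of $N$ reaches the strongly relativistic regime. In particular there are boson stars with arbitrarily large mass, arbitrarily small lapse, binding energy arbitrarily close to the whole rest mass, and a non-empty ergoregion.
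\end{abstract}

\maketitle

\section{Introduction}

Boson stars are standing waves of a complex scalar field held together by their own gravity. They were found numerically in \cite{Ka,RB}, and have become a standard model of a compact object without horizon. They solve the Einstein--Klein--Gordon system
\begin{equation}\label{ekg}
\mathrm{Ric}(g)=2\,\mathrm{Re}\,(d\bar\Phi\otimes d\Phi)+m^2|\Phi|^2g,\qquad \Box_g\Phi=m^2\Phi
\end{equation}
on $\R\times\R^3$, where Newton's constant is $1$ and a factor $\sqrt{8\pi}$ is absorbed in $\Phi$. In cylindrical coordinates $(\rho,\varphi,z)$, rotating stars have the form
\begin{equation}\label{ansatz}
\begin{gathered}
\Phi=f\,e^{i(\ell\varphi-\omega t)},\\
g=-B^2e^{-2u}dt^2+\rho^2e^{2u}(d\varphi-w\,dt)^2+e^{2\gamma-2u}(d\rho^2+dz^2),
\end{gathered}
\end{equation}
where $\ell\ge1$ is an integer and $f,B,u,w,\gamma$ are real functions of $(\rho,z)$. We denote by $M$ the ADM mass and by $N$ the particle number. The angular momentum is $J=\ell N$, and $Be^{-u}$ is the lapse.

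Solutions of this form were computed in \cite{SM,YE}. The numerical results show two effects of rotation. First, spherical ground states obey Kaup's limit $mM\le0.633$, whereas the largest mass of a rotating star grows with $\ell$. Second, rotating stars can have an ergoregion, that is a region where $\partial_t$ is spacelike; see \cite{KKLS,GSG}. An ergoregion without a horizon is the setting of Friedman's instability \cite{Fr,Mo}. The problem considered here is to prove that there are boson stars of arbitrarily large mass, and boson stars with ergoregions.

To our knowledge the published existence theory for boson stars covers only spherical symmetry, where it is due to Bizo\'n and Wasserman \cite{BW}. Chodosh and Shlapentokh-Rothman \cite{CS} constructed black holes close to Kerr which carry a field of the form (\ref{ansatz}), and they point out after their Open Problem 1 that a construction of non-spherical boson stars was missing. The rotating bodies obtained for other matter models in \cite{He,AKR} are perturbations of Newtonian or static ones. For recent variational results on Newtonian boson stars see \cite{CNS}. Ergoregions do not occur near the Newtonian limit.

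We prove that a rotating boson star exists whenever
$$
0<m^2N\le c_0\,\ell ,
$$
with $c_0$ independent of $\ell$. If $\ell\to\infty$ with $m^2N/\ell$ fixed, these stars satisfy $mM\to\infty$ and $M/(mN)\to0$, and they eventually have ergoregions. We do not compute $c_0$, and we make no claim about uniqueness or stability.

Our starting point is the method used by Bellazzini and Bonanno \cite{BB} for vortices of nonlinear Schr\"odinger equations, which is a form of concentration-compactness \cite{Li}. They minimize the energy at fixed charge among cylindrically symmetric functions, find a non-zero weak limit by translating along the axis, and exclude a splitting of the charge by a dilation, under which the singular potential $\ell^2/\rho^2$ can only help. We show that the ADM mass has a dilation with the same property. That stationary solutions are critical points of the mass goes back at least to Bardeen \cite{Ba}. The positive expression for the mass that we use is Brill's \cite{Br}, with the rotational term as in Dain \cite{Da}.

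There are two new difficulties. The Hamiltonian constraint is not weakly closed, and we replace it by a penalty. Moreover, minimizing sequences could collapse onto the axis, and we prevent this by an obstacle. Most of the work goes into showing that neither device is felt by a minimizer. For the obstacle this follows from a maximum principle for the norm of the Killing field $\partial_t+(\omega/\ell)\partial_\varphi$. For the penalty it follows from a Pohozaev identity with a logarithmic vector field.

In Section \ref{s2} we set up the problem and state the existence theorems. The minimum is found in Section \ref{s3}, and in Section \ref{s4} we show that it solves (\ref{ekg}). Section \ref{s5} treats the strongly relativistic regime.

\section{The elliptic problem}\label{s2}

Let $\Pi=\{(\rho,z):\rho>0\}$. We identify functions on $\Pi$ with axisymmetric functions on $\R^3$, and a function $h$ with the measure $h\,dx$. The symbols $\int$, $\dv$, $\|\cdot\|_p$ refer to $\R^3$. The symbols $\iint$, $\fint$ (average) and $\Delta$ refer to the flat half plane. The operator $\Delta_n=\Delta+(n-2)\rho^{-1}\partial_\rho$ is the Laplacian of $\R^{n}=\R^{n-1}\times\R$ on functions of $(\rho,z)$.

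Put $\delta=m/\ell$, $\Omega=\omega/\ell$, $y=\Omega-w$, and
\begin{gather}
V_1=\delta^2e^{-2u},\qquad V_2=\rho^{-2}e^{-4u},\qquad V=V_1+V_2,\qquad F=\ell e^{\gamma}f,\label{VF}\\
P=\frac{yF}{B},\qquad Z=\frac{\nabla y}{2BV_2},\label{PZ}\\
k=V_2|Z|^2,\qquad E_0=P^2+VF^2,\qquad E=|\nabla u|^2+|\nabla f|^2+k+E_0 .\label{E}
\end{gather}
In terms of $W=\rho B$, $\psi=u+\log\rho$ and $\Gamma=\gamma+\log\rho$, the Lagrangian of (\ref{ekg}) for the fields (\ref{ansatz}) is, up to a factor and a divergence,
\begin{equation}\label{lag}
-\nabla W\cdot\nabla\Gamma+W(|\nabla\psi|^2+|\nabla f|^2)-\frac{e^{4\psi}}{4W}|\nabla y|^2
+\ell^2e^{2\Gamma}f^2\Big(W(\delta^2e^{-2\psi}+e^{-4\psi})-\frac{y^2}{W}\Big).
\end{equation}
Its Euler--Lagrange equations are
\begin{align}
-\Delta\gamma-2u_\rho/\rho&=E,\label{e1}\\
\dv Z&=2PF,\label{e2}\\
-\Delta_4B&=2B(VF^2-P^2),\label{e3}\\
-\dv(B\nabla u)-B_\rho/\rho&=B\big(2k+(V_1+2V_2)F^2\big),\label{e4}\\
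\dv(B\nabla f)&=\ell^2e^{2\gamma}(BV-y^2/B)f.\label{e5}
\end{align}
They are the Klein--Gordon equation and all the Einstein equations except the trace-free part of the $(\rho,z)$ block. With $q=\gamma-2u$ and $\partial=\partial_\rho-i\partial_z$, that part reads $\CC=0$, where
\begin{equation}\label{hopf}
\begin{split}
\CC&=\partial^2W-2\,\partial W\partial\Gamma+2W\big((\partial\psi)^2+(\partial f)^2\big)-\frac{e^{4\psi}}{2W}(\partial y)^2\\
&=\rho\Big(\partial^2B-4\,\partial B\,\partial u+2B\big((\partial u)^2+(\partial f)^2\big)-\frac{\rho^2e^{4u}}{2B}(\partial y)^2\Big)-2(B+\rho\,\partial B)\,\partial q .
\end{split}
\end{equation}
For smooth solutions of (\ref{e1})--(\ref{e5}), $\CC$ is a holomorphic function of $\rho+iz$. This is the conservation of the stress tensor of (\ref{lag}), because the last term of (\ref{lag}) equals $-\frac12\Delta W$ by (\ref{e3}). We also note that $8\pi J=8\pi\ell N=\int 2PF$, and that (\ref{e3}) and (\ref{e4}) give
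\begin{equation}\label{lapse}
-\dv(B\nabla v)=B(2k+2P^2-V_1F^2),\qquad v:=u-\log B .
\end{equation}

We shall solve (\ref{e1}) for $\gamma$ with the condition $q=0$ on the axis. For $x,x'\in\overline\Pi$ let $d$ be their distance, and $d_*$ the distance from $x$ to $(-\rho',z')$. The Green function of $\Pi$ divided by $\rho'$ is
$$
H(x,x')=\frac{\log(d_*/d)}{2\pi\rho'}=\frac{\rho}{2\pi}\int_{-1}^1\frac{d\tau}{\rho^2+\rho'^2-2\rho\rho'\tau+(z-z')^2},
\qquad |\nabla_{x'}H|\le\frac{C\rho}{d\,d_*^2}.
$$
For a finite axisymmetric signed measure $\mu$ on $\R^3$, and for $u\in L^6$, we set
$$
\G\mu(x)=\frac1{2\pi}\int H(x,\cdot)\,d\mu,\qquad Tu(x)=-2\iint\partial_{\rho'}H(x,\cdot)\,u .
$$
Then $-\Delta\G h=h$ and $-\Delta Tu=2u_\rho/\rho$ in $\Pi$. The bound on $\nabla H$ and H\"older's inequality give
\begin{equation}\label{T}
|Tu|\le C\rho^{-1/2}\|u\|_6,\qquad |Tu|\le C\|u\|_\infty .
\end{equation}
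Since $T1=2$, the function $Tu$ tends to $2u$ at each point of the axis where $u$ is continuous.

Let $\N_n=(-\Delta_n)^{-1}$ and $\N=\N_3$. The kernel of $\N_n$ on $\Pi$ is comparable with $(\rho'/d_*)^{n-2}(1+\log(d_*/d))$, and $\N_4h=\rho^{-1}\G(\rho h)$. Convolution with $|x|^{-2}$ in $\R^3$ has the kernel $2\pi\rho'/(d\,d_*)$. Hence for $h\ge0$
\begin{equation}\label{comp}
\G h+\N_4h\le C\N h,\qquad |\nabla\N_4h|\le C\iint\frac{\rho'^2\,h}{d\,d_*^2}\le C\,|x|^{-2}*h .
\end{equation}

We now introduce the minimization problem. Its unknown is an axisymmetric quintuple $U=(u,f,P,Z,\mu)$. Here $u,f\in D^{1,2}(\R^3)$ with $f\ge0$, the function $P$ and the vector field $Z=(Z^\rho,Z^z)$ are measurable, and $\mu$ is a finite signed measure on $\R^3$. We define
$$
\gamma:=\G\mu+Tu,
$$
and then $V,F,k,E_0,E$ by (\ref{VF}) and (\ref{E}). The class $\A$ is given by the conditions
\begin{gather}
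u\ge-1,\qquad u\le1\ \text{ on }\{\rho<1\},\qquad \mu\ge0\ \text{ on }\{0\le\rho<\tfrac12\},\tag{\textbf{A1}}\label{A1}\\
E,\ PF\in L^1(\R^3),\qquad \dv Z=2PF\ \text{ in the sense of distributions on }\Pi .\tag{\textbf{A2}}\label{A2}
\end{gather}
Writing $\|\cdot\|$ for the total variation, we put
$$
\M(U)=\Psi(E,\mu):=\int E+\frac12\|E-\mu\|,\qquad Q(U)=\int2PF,
$$
and
\begin{equation}\label{min}
I=I(\ell,\delta):=\inf\{\M(U):U\in\A,\ Q(U)=1\}.
\end{equation}
If $\mu=E$ then (\ref{e1}) holds, and $\M/8\pi$ is Brill's mass. Notice that $\|\mu\|\le2\M(U)$ and
\begin{equation}\label{mono}
\Psi(E+\nu,\mu)\ge\Psi(E,\mu)+\tfrac12\|\nu\|\qquad\text{for every measure }\nu\ge0 .
\end{equation}

Our existence results are the following.

\begin{thm}\label{t1}
There is $\delta_0>0$ such that, for all $\ell\ge1$ and $0<\delta\le\delta_0$, the infimum (\ref{min}) is attained and $I<\delta$.
\end{thm}

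By a \emph{boson star} we mean a solution (\ref{ansatz}) of (\ref{ekg}) which is smooth on $\R\times\R^3$, has positive lapse, and is asymptotically flat: in Cartesian coordinates the derivatives of order $n\ge0$ of $g-g_{\rm Minkowski}$ are $O(|x|^{-1-n})$, and $\Phi$ decays exponentially.

\begin{thm}\label{t2}
There is $c_0>0$ such that for every $m>0$, every integer $\ell\ge1$ and every $N\in(0,c_0\ell/m^2]$ there is a boson star with particle number $N$ and angular momentum $\ell N$. It satisfies $f>0$ off the axis and
$$
0<\omega N<M<mN .
$$
Up to a homothety it is given by a minimizer of (\ref{min}) with $\delta^2=8\pi m^2N/\ell$, and $M/(mN)=I/\delta$.
\end{thm}

From now on $\delta$ is smaller than an absolute constant. The constants $C,c$ in estimates which restrict $\delta$ do not depend on $\ell$ or $\delta$. In qualitative arguments (compactness, regularity, decay) they may depend on both.

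\section{Proof of Theorem \ref{t1}}\label{s3}

We begin with an abstract statement, which takes the place of Theorem 3.1 in \cite{BB}.

\begin{thm}\label{abs}
Let $\A$ be a set, $\M:\A\to[0,\infty)$, $Q:\A\to\R$, and let $I=\inf_{Q=1}\M$ be finite. Suppose that
\begin{itemize}
\item[(a)] $\M(U)>I|Q(U)|$ whenever $0<|Q(U)|<1$;
\item[(b)] if $|Q(U)|\ge1$, there is $\tilde U$ with $Q(\tilde U)=1$ and $\M(\tilde U)\le\M(U)$;
\item[(c)] there are $\kappa>I$ and $U^1,U^2,\ldots\in\A$ such that
$$
\liminf_{L\to\infty}\Big\{\sum_{i\le L}\M(U^i)+\kappa\Big|1-\sum_{i\le L}Q(U^i)\Big|\Big\}\le I .
$$
\end{itemize}
Then $I$ is attained.
\end{thm}

\begin{proof}
By (c) we have $\M(U^i)\le I$ for all $i$. So by (b) it suffices to find $i$ with $|Q(U^i)|\ge1$. Suppose that there is none. The expression in braces is at least
$$
I+\sum_{i\le L}\big(\M(U^i)-I|Q(U^i)|\big).
$$
By (a) and (c), $Q(U^i)=0$ for all $i$. Then (c) gives $\kappa\le I$, a contradiction.
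\end{proof}

The next lemmas verify these assumptions for (\ref{min}). Let $K=|\nabla f|^2+V_2F^2+k$.

\begin{lem}\label{dil}
For $U\in\A$ and $\theta\ge1$ there is $U_\theta\in\A$ with
\begin{equation}\label{scal}
Q(U_\theta)=\theta\,Q(U),\qquad \M(U_\theta)=\theta\,\Psi\big(E-(1-\theta^{-2})K,\ \mu\big).
\end{equation}
Moreover (a) and (b) hold.
\end{lem}

\begin{proof}
Treating $\mu$ as a density, put
$$
U_\theta(\theta x)=\big(u,\ \theta^{-1}f,\ \theta^{-1}P,\ \theta^{-1}Z,\ \theta^{-2}\mu\big)(x).
$$
Then $\gamma_\theta(\theta x)=\gamma(x)$ and $E_\theta(\theta x)=\theta^{-2}(E-K)(x)+\theta^{-4}K(x)$. Condition (\ref{A2}) is preserved, and so is (\ref{A1}) because $\theta\ge1$. This proves (\ref{scal}).

Multiplying $(P,Z)$ by $t\in[-1,1]$ multiplies $Q$ by $t$ and, by (\ref{mono}), does not increase $\M$. This gives (b), and reduces (a) to the case $Q(U)>0$. In that case $K\not\equiv0$, so with $\theta=1/Q(U)$ we get $I\le\M(U_\theta)<\theta\M(U)$.
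\end{proof}

\begin{lem}\label{bind}
$I<\delta$.
\end{lem}

\begin{proof}
Take $0\le F_0\in C_c^\infty(\Pi)$ with $2\delta\int F_0^2=1$. For $\tau>0$ and large $\lambda$ let
$$
F=\lambda^{-3/2}F_0(x/\lambda),\quad P=\delta F,\quad u=\frac\tau\lambda F_0(x/\lambda),\quad
Z=\Big(\frac1\rho\int_0^\rho2PF\rho'\,d\rho',\ 0\Big).
$$
Put $\mu=|\nabla u|^2+k+E_0$. This determines $\gamma$, and we set $f=e^{-\gamma}F/\ell$. The functions $\gamma(\lambda\,\cdot)$ are bounded in $C^1$ on the support of $F_0$. Hence $\int K=O(\lambda^{-2})$ and
$$
\M(U)=\delta+\frac1\lambda\Big(\tau^2\int|\nabla F_0|^2-2\tau\delta^2\int F_0^3\Big)+O(\lambda^{-2}).
$$
Choose $\tau$ small and then $\lambda$ large.
\end{proof}

We shall use the inequality of Brezis and Merle \cite{BM}: if $h$ is the logarithmic potential of a planar measure $\nu$, with $-\Delta h=\nu$, then $e^{p|h|}$ is locally integrable when $p\|\nu\|<4\pi$, with a bound depending on $4\pi-p\|\nu\|$.

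For $x\in\Pi$ let $D_x$ be the disc with centre $x$ and radius $\rho(x)/2$, and put
$$
\sigma_x=\int_{D_x}|\nabla u|^2+\Big(\int_{D_x}u^6\Big)^{1/3}.
$$
Fix a countable set $X\subset\{\rho\ge1\}$ such that the discs $D_x$, $x\in X$, cover $\{\rho\ge1\}$ with bounded overlap. Then $\sum_X\sigma_x^3\le C\M(U)^3$.

\begin{lem}\label{loc}
Let $\M(U)\le\delta$. Then
\begin{equation}\label{exp}
\fint_{D_x}\big(e^{100|\gamma|}+e^{100|u|}\big)\le C\qquad\text{if }\rho(x)\ge\tfrac14 .
\end{equation}
If $\eta>0$, $X'\subset X$ and $S=\{u>\eta\}\cap\bigcup_{X'}D_x$, then
\begin{equation}\label{deep}
\int_SF^2\le C_\eta\,\ell^2\M(U)\Big(\sum_{X'}\frac{\sigma_x^4}{\rho(x)}\Big)^{2/3}.
\end{equation}
\end{lem}

\begin{proof}
We have $H\le C\rho^{-1}(1+\log^+(\rho/d))$ and $\|\mu\|\le2\delta$. So the bound for $\gamma$ follows from Jensen's inequality and (\ref{T}). When $D_x$ is rescaled to unit size, the square of the planar $H^1$ norm of $u$ is at most $C\sigma_x/\rho(x)\le C\delta$. Trudinger's inequality completes the proof of (\ref{exp}). By the Cauchy--Schwarz and Sobolev inequalities,
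$$
\int_{D_x\cap\{u>\eta\}}e^{3\gamma}\le C\rho(x)^3\Big(\fint_{D_x}(u/\eta)^{16}\Big)^{1/2}\le C_\eta\frac{\sigma_x^4}{\rho(x)} .
$$
It remains to use $\int_SF^2\le\ell^2\|f\|_6^2\,(\int_Se^{3\gamma})^{2/3}$.
\end{proof}

Outside $\{u>\eta,\ \rho\ge1\}$ we have $V\ge\delta^2e^{-2\eta}$, by (\ref{A1}). Since $E_0\ge2\sqrt V|PF|$,
\begin{equation}\label{shallow}
E\ge\delta e^{-\eta}\,|2PF|\qquad\text{outside }\{u>\eta,\ \rho\ge1\}.
\end{equation}

\begin{lem}\label{split}
Assumption (c) holds.
\end{lem}

\begin{proof}
Let $U_n$ be a minimizing sequence with $\M(U_n)\le\delta$. Fix $\eta>0$ such that $\kappa:=\delta e^{-\eta}>I$. By (\ref{deep}) and the lower bound on $V$, the sequence $F_n$ is bounded in $L^2$.

\emph{Weak limits.} Translate $U_n$ arbitrarily along the axis and pass to a subsequence. Then $u_n$, $f_n$, $P_n$, $V_{2,n}^{1/2}Z_n$ and $\mu_n$ converge weakly. The limits define a quintuple $U$ which satisfies (\ref{A1}). Since $H(x,\cdot)$ vanishes at infinity, $\gamma_n\to\gamma$ in $L^1_{loc}(\Pi)$. We may assume that $u_n$, $f_n$ and $F_n$ converge almost everywhere. By Trudinger's inequality $Z_n\to Z$ as distributions on $\Pi$. Each term of $E_n$ is the square of a weakly convergent sequence, so $E_n\rightharpoonup E+\nu$ with $\nu\ge0$.

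We claim that $P_nF_n\rightharpoonup PF$ as measures on $\R^3$. Let $\iota$ be the defect. It does not charge the axis, because $|P_nF_n|\le C\rho E_n$ for $\rho<1$. Consider the points of $\Pi$ where the weak limit of the planar measures $|\mu_n|/(2\pi\rho)$ has an atom of mass at least $1$. They form a locally finite subset of $\{0<\rho<1\}$. Away from them $F_n$ is bounded in $L^3_{loc}$, by the Brezis--Merle inequality, so $\iota$ vanishes there. Thus $\iota$ is a sum of Dirac masses in $\Pi$, and $\dv Z=2PF+2\iota$. But $Z\in L^2_{loc}$ for $\rho<1$, and points of the plane have zero capacity. Hence $\iota=0$. In particular $U\in\A$.

\emph{Choice of the translations.} For $\eps>0$, call $x\in X$ bad for $U_n$ if $\sigma_x>\eps\rho(x)$. The number of bad points, and their distance from the axis, are bounded in terms of $\eps$. By a diagonal argument we find sequences $z_n^i$, with $|z_n^i-z_n^j|\to\infty$ for $i\ne j$, having two properties. The translates of $U_n$ by $z_n^i$ converge as above to some $U^i\in\A$. For each $\eps$, the bad discs stay at bounded distance from the points $(0,z_n^i)$, $i\le L(\eps)$.

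Let $L\ge L(\eps)$. Let $\mathcal B$ be a large ball about the origin whose boundary is not charged by any of the limit measures. In the translates of $\mathcal B$ by $z_n^i$, $i\le L$, we use the lower semicontinuity of the total variation and (\ref{mono}). Outside them we use (\ref{shallow}). The exceptional set there is covered by discs which are not bad, so by (\ref{deep}) it contributes at most $C\eps^{1/3}$ to $\int|P_nF_n|$. We obtain
$$
I\ge\sum_{i\le L}\Psi(1_{\mathcal B}E^i,1_{\mathcal B}\mu^i)+\kappa\Big|1-\sum_{i\le L}\int_{\mathcal B}2P^iF^i\Big|-C\eps^{1/3}.
$$
Let $\mathcal B$ increase to $\R^3$, then $L\to\infty$, then $\eps\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Combine Lemmas \ref{dil}, \ref{bind} and \ref{split} with Theorem \ref{abs}.
\end{proof}

\section{Proof of Theorem \ref{t2}}\label{s4}

Let $U$ be a minimizer. The functions $B$ and $y$ will be its Lagrange multipliers.

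We use standard elliptic theory \cite{GT}, Gehring's lemma on reverse H\"older inequalities \cite[Chapter V]{Gi}, and Meyers' theorem \cite{Me}: for given $p$, interior $W^{1,p}$ estimates hold for $\dv(A\nabla\,\cdot)$ when $A$ is uniformly close to the identity. We also use that, for $C^{-1}\le A\le C$, the Green function of $\dv(A\nabla\,\cdot)$ is comparable with the Newtonian one \cite{LSW}. Together with the local bound for subsolutions, this has the following consequence. Let $\mathcal B'\subset\mathcal B$ be concentric balls in $\R^n$, $n\ge3$, of radii $\frac18$ and $\frac14$. If $0\le h\in H^1(\mathcal B)$ and $\dv(A\nabla h)\ge\nu_1-\nu_2$ with $0\le\nu_i\in L^1$, then
\begin{equation}\label{pot}
\sup_{\mathcal B'}\big(h+\N_n(1_{\mathcal B'}\nu_1)\big)\le C\Big(\|h\|_{L^1(\mathcal B)}+\sup_{\mathcal B}\N_n(1_{\mathcal B}\nu_2)\Big).
\end{equation}
Since the axis has zero capacity, such differential inequalities for $H^1$ functions need only be checked off the axis.

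Let $\Sigma$ be the set of points of $\Pi$ where the planar measure $\mu/(2\pi\rho)$ has an atom of mass at least $2\pi$. It is locally finite in $\Pi$ and contained in $\{\rho\le C\delta\}$. Near every other point of $\Pi$ we have $e^\gamma\in L^{2+\eps}$ for some $\eps>0$.

\begin{lem}\label{mult}
There is a Borel function $B$ with $|B-1|\le\frac12$ and
\begin{equation}\label{slack}
\int(B-1)\,d(E-\mu)=\tfrac12\|E-\mu\|
\end{equation}
for which (\ref{EL}) below holds. In $\Pi\setminus\Sigma$ the function $f$ is locally bounded away from zero and solves (\ref{e5}). There are a function $y$ satisfying (\ref{PZ}) and a number $\Omega$ such that $w=\Omega-y\in D^{1,2}(\R^5)$ and
\begin{equation}\label{omega}
0\le y\le\Omega,\qquad 0<\Omega<I<\delta,\qquad \int Bk=\int wPF .
\end{equation}
\end{lem}

\begin{proof}
Consider the convex cone of all $(u',\mu',\phi,\eta,p,Z',s)$ with the following properties.
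\begin{itemize}
\item $u'\in H^1\cap L^\infty$ has compact support in $\Pi$, the finite measure $\mu'$ is absolutely continuous with respect to $dx+|\mu|$, and $u+tu'$, $\mu+t\mu'$ satisfy (\ref{A1}) for small $t>0$. Moreover
\begin{equation}\label{adm}
\int E_0\,e^{\eps\G|\mu'|}<\infty\qquad\text{for some }\eps>0 .
\end{equation}
\item $\phi\in H^1_{loc}(\Pi)$ is bounded, has bounded support, and $f\nabla\phi\in L^2$. Further $0\le\eta\in C_c^\infty(\Pi\setminus\Sigma)$.
\item $p$ and $Z'$ are bounded with compact support in $\Pi$, and $\dv Z'=2pF$. Finally $s\ge0$.
\end{itemize}
Put $\gamma'=\G\mu'+Tu'$. With the convention $0/0=0$, the quintuple
$$
\Big(u+tu',\ (f+t\eta)e^{t\phi},\ (P+tp)e^{-t(\phi+\gamma')}\frac{f}{f+t\eta},\ Z+tZ',\ \mu+t\mu'\Big)
$$
belongs to $\A$ and has $Q=1$ for small $t>0$. Divide its third and fourth entries by $\theta=1+st$, and apply Lemma \ref{dil}. Using $f/(f+t\eta)\le1$ and (\ref{mono}), we get
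$$
I\le(1+st)\,\Psi(E+tE',\mu+t\mu')+o(t),
$$
where
\begin{align*}
\tfrac12E'={}&\nabla u\cdot\nabla u'-\big(2k+(V_1+2V_2)F^2\big)u'+\nabla f\cdot\nabla(f\phi+\eta)+\ell^2e^{2\gamma}Vf\eta\\
&+(VF^2-P^2)(\phi+\gamma')+Pp+V_2Z\cdot Z'-s(K+P^2+k).
\end{align*}
The directional derivative of $\Psi$ is the maximum of $\int BE'+\int(1-B)\,d\mu'$ over all $B$ with $|B-1|\le\frac12$ and (\ref{slack}). These $B$ form a convex, weakly$^*$ compact subset of $L^\infty(dx+|\mu|)$. By the minimax theorem \cite{Si}, one of them satisfies
\begin{equation}\label{EL}
sI+\int BE'+\int(1-B)\,d\mu'\ge0\qquad\text{on the whole cone.}
\end{equation}

The variations $\eta$ show that $f$ is a supersolution of an equation with potential locally in $L^{1+\eps}$. As $f\not\equiv0$, the weak Harnack inequality bounds it locally from below in $\Pi\setminus\Sigma$. Then $\phi=\chi/f$, with $\chi\in C_c^\infty(\Pi\setminus\Sigma)$, gives (\ref{e5}). General $\phi$, and $\phi=\zeta^2$, give
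\begin{gather}
\tfrac12\dv(B\nabla f^2)=B(|\nabla f|^2+VF^2-P^2)\quad\text{in }\R^3,\label{f2}\\
\int B\big(|\nabla(\zeta f)|^2+\zeta^2(VF^2-P^2)\big)=\int Bf^2|\nabla\zeta|^2 .\label{agmon}
\end{gather}

The variations $Z'$ with $p=0$ show that $2BV_2Z$ is a gradient $\nabla y$. Every bounded, compactly supported $p$ with $pF$ bounded and $\int pF=0$ admits a field $Z'$, and then $\int(BP-yF)p=0$. After adding a constant to $y$ we have (\ref{PZ}). Since $u\ge-1$, we have $\int\rho^2|\nabla y|^2\le C\int k$. So there is a constant $\Omega$ with $w=\Omega-y\in D^{1,2}(\R^5)$.

The weight $e^{4u}$ is locally of Muckenhoupt class $A_2$ in $\Pi$, because $u\in H^1_{loc}(\Pi)$. By mollification, (\ref{e2}) can be tested with bounded compactly supported functions $\chi$ such that $|\nabla\chi|^2/V_2\in L^1$. We test it with $\vartheta(w)$, where $\vartheta$ is bounded and Lipschitz and $\vartheta(0)=0$. A cutoff near the axis is harmless because $u\le1$ there. A cutoff in $A_R=\{R<|x|<2R\}$ produces an error at most
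$$
\frac CR\Big(\int_{A_R}\rho^2e^{4u}w^2\Big)^{1/2}\le C\Big(\int_{A_R}\rho^2|w|^{10/3}\Big)^{3/10}\to0,
$$
by H\"older's inequality in $\R^5$, (\ref{A1}) and (\ref{exp}). Therefore
$$
\int Bk\,\vartheta'(w)=\int B^{-1}F^2y\,\vartheta(w).
$$
Take $\vartheta$ equal to zero between $0$ and $\Omega$, and strictly increasing elsewhere. The right side is non-positive, so $w$ lies between $0$ and $\Omega$. Now $\vartheta(w)=w$ gives the identity in (\ref{omega}). Since $Q=1$, it can be written $\Omega=2\int B(k+P^2)$, so $\Omega>0$. Finally the variation $s$ gives $I\ge\Omega+2\int BK>\Omega$.
\end{proof}

Define $\tilde B=1+\N_4\big(2B(VF^2-P^2)\big)$. If $P^2\le\frac12VF^2$ on $\{\rho<R\}$, then $f$ is a subsolution there. We apply (\ref{pot}) first to $f$ and then, using (\ref{f2}), to $f^2$. Since $\|f\|_6^2+\int E\le C\delta$, we obtain with (\ref{comp})
\begin{equation}\label{kato}
P^2\le\tfrac12VF^2\text{ on }\{\rho<R\}\quad\Longrightarrow\quad
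\N(|\nabla f|^2+E_0)+|\tilde B-1|\le C\delta\text{ on }\{\rho\le R-\tfrac12\}.
\end{equation}

\begin{lem}\label{BB}
We have $B=\tilde B$ almost everywhere with respect to $dx+|\mu|$, and $\mu=E$ on $\{0\le\rho<\frac12\}$. Identifying $B$ with $\tilde B$, we have $B,f\in W^{2,40}_{loc}(\Pi)$, equation (\ref{e3}) holds, and $E-\mu$ is concentrated on $\{|B-1|=\frac12\}$.
\end{lem}

\begin{proof}
On $\{\rho<1\}$ we have $V\ge e^{-4}$ and $P\le2\delta F$. So (\ref{kato}) applies with $R=1$. For a variation $\mu'$ alone, (\ref{EL}) and Fubini's theorem give
\begin{equation}\label{Bvar}
\int(\tilde B-B)\,d\mu'\ge0 .
\end{equation}
Bounded densities with compact support in $\Pi$ satisfy (\ref{adm}). So does $\mu'=\pm1_S|\mu|$ if $S$ is a compact subset of $\Pi\setminus\Sigma$, because $E_0\in L^{1+\eps}$ near $S$.

We claim that the same is true if $S$ is a point of $\Sigma$ or a compact subset of the axis. Let $h=\G(1_S\mu)$, which is bounded away from $S$. By (\ref{A1}) we have $\gamma\ge h-C$ on $\{\rho<\frac14\}$. If $S$ is a point of $\Sigma$ at distance $d$, then near it $|\nabla h|\le C/d\le Ce^h$. If $S$ lies on the axis, $h$ is non-negative and harmonic in $\Pi$, so $|\nabla h|\le h/\rho\le e^h/\rho$. In both cases $f^2|\nabla h|^2\le CVF^2$ near $S$. In (\ref{agmon}) take $\zeta=\chi e^{\eps\min(h,n)}$, where $\chi$ is a cutoff around $S$ and $\eps$ is small. Absorbing the term with $\nabla h$ and letting $n\to\infty$, we get (\ref{adm}).

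On $\{\rho\ge\frac12\}$ both signs of $\mu'$ are allowed, so $B=\tilde B$ there. On $\{\rho<\frac12\}$, (\ref{Bvar}) gives $B\le\tilde B<\frac32$ almost everywhere, and $B\ge\tilde B>\frac12$ $\mu$-almost everywhere. By (\ref{slack}) these imply $E\le\mu$ and $\mu\le E$ respectively. Since $E>0$ almost everywhere, $B=\tilde B$ there as well.

In particular $\Sigma=\emptyset$, and by (\ref{exp}) and the Brezis--Merle inequality $e^{|\gamma|}\in L^{100}_{loc}(\Pi)$. Now (\ref{e3}) and (\ref{e5}) give the regularity, and (\ref{slack}) gives the last claim.
\end{proof}

Next we remove the obstacles.

\begin{lem}\label{obst}
We have $u\ge-C\sqrt\delta$ everywhere and $|u|\le C\sqrt\delta$ on $\{\rho\le6\}$. Hence (\ref{e4}) holds in $\Pi$, and (\ref{lapse}) holds in $\R^3$. Moreover $|B-1|+|\gamma|\le C\sqrt\delta$ on $\{\rho\le4\}$.
\end{lem}

\begin{proof}
For a variation $u'$ we have $\gamma'=\G(2u'_\rho/\rho)$, so that
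$$
\int B(VF^2-P^2)\gamma'=\int(B-1)u'_\rho/\rho .
$$
Thus (\ref{EL}) gives (\ref{e4}) and (\ref{lapse}) with $\le$ when they are tested with bounded non-negative $H^1$ functions, compactly supported in $\Pi$, which vanish on $\{u\le-\frac12\}$. It gives them with $\ge$ for those which vanish on $\{u\ge\frac12,\ \rho<1\}$.

\emph{Step 1: a maximum principle.} Let $a=1/(BV_2)$ and
$$
\Lambda=y^2-B^2V_2 .
$$
This is the squared norm of $\partial_t+\Omega\partial_\varphi$ divided by that of $\partial_\varphi$. We have
$$
a\nabla\Lambda=4yZ+4B\nabla u-2\nabla B+2B\nabla\log\rho,\qquad \dv(yZ)=2B(k+P^2).
$$
Hence
$$
\dv(a\nabla\Lambda)=8B(k+P^2)+4\big(\dv(B\nabla u)+B_\rho/\rho\big)-2\Delta_4B .
$$
For test functions of the first kind we conclude that
\begin{equation}\label{mp}
\dv(a\nabla\Lambda)\ge4B^{-1}F^2\Lambda,\qquad\text{while}\qquad\dv(a\nabla y)=4B^{-1}F^2y .
\end{equation}
Since $y\le\delta$, we have $\Lambda+y<0$ on $\{u\le1,\ \rho\le11\}$. Moreover $\int|\nabla u^4|\le C\delta^2$. By Fubini's theorem and (\ref{A1}) there are rectangles $\mathcal R=(\rho_1,\rho_2)\times(-z_1,z_2)$, with $0<\rho_1<1$, $10<\rho_2<11$ and $z_1,z_2$ arbitrarily large, on whose boundary $u\le1$. The function $\chi=1_{\mathcal R}(\Lambda+y)_+$ is bounded, vanishes where $u\le1$, and $a|\nabla\chi|^2\in L^1$. Testing the sum of the relations (\ref{mp}) with $\chi$ we get $\chi=0$. Therefore $y\le B^2V_2$ on $\{\rho<10\}$, and there
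$$
\beta:=\frac{y^2}{B^2V_2}=\frac{P^2}{V_2F^2}\le y\le\delta .
$$
So (\ref{kato}) holds with $R=10$.

\emph{Step 2: the gradient of $B$.} For $\nu\ge0$ we have $\N\big((|x|^{-2}*\nu)^2\big)\le C\|\N\nu\|_\infty^2$. Indeed, splitting $\R^3$ according to which of $x_1,x_2$ is nearer, and using Newton's theorem,
$$
\int\frac{dx'}{|x-x'|\,|x'-x_1|^2|x'-x_2|^2}\le\frac{C}{|x_1-x_2|}\Big(\frac1{|x-x_1|}+\frac1{|x-x_2|}\Big).
$$
We use (\ref{comp}) and apply this to $\nu=1_{\{\rho<9\}}E_0$. The rest of $E_0$ contributes to $\nabla B$ a term which is $O(\delta)$ in $L^2\cap L^\infty(\{\rho<8\})$. Thus $\N(1_{\{\rho<8\}}|\nabla B|^2)\le C\delta^2$. In particular $v\in H^1_{loc}(\R^3)$.

\emph{Step 3: the lower bound.} By (\ref{lapse}), $\dv(B\nabla v_-)\ge-BV_1F^2$. So (\ref{pot}) and (\ref{kato}) give $u\ge-C\sqrt\delta$ on $\{\rho\le7\}$. If $\rho(x)\ge7$, then $-\dv(B\nabla u)\ge B_\rho/\rho$ in $D_x$. Rescale $D_x$ to unit size. Then $\nabla B$ is $O(\delta)$ in $L^{3/2}$ by (\ref{comp}), and $u$ is $O(\sqrt\delta)$ in $L^2$. The planar local maximum principle gives the same lower bound. From now on the inequalities with $\le$, and (\ref{mp}), hold without restriction.

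\emph{Step 4: the upper bound.} On $\{0<\rho<10\}$ put
$$
h=-\log(-\Lambda)=4u+2\log(\rho/B)-\log(1-\beta).
$$
Then $B(1-\beta)\nabla h=a\nabla\Lambda$, which is locally in $L^2$ because $|yZ|^2\le Ck$. By (\ref{mp}),
$$
\dv\big(B(1-\beta)\nabla h\big)\ge-4BV_2F^2 .
$$
Applying (\ref{pot}) to $h_+$ we get $u\le C$ for $1\le\rho\le8$. By (\ref{A1}), $|u|\le C$ on $\{\rho\le8\}$.

In this region of $\R^5$, equation (\ref{e2}) is uniformly elliptic, and $\dv_{\R^5}(e^{4u}B^{-1}\nabla y^2)\ge c|\nabla y|^2$. By (\ref{pot}) the local $\N_5$-potential of $|\nabla y|^2$ is at most $C\delta^2$. Now $k\le C\rho^2|\nabla y|^2$, and for bounded $d_*$ the kernel of $\N_5$ dominates $\rho'^2$ times that of $\N_3$. So $\N k\le C\delta$ on $\{\rho\le7\}$. Then (\ref{lapse}) and (\ref{pot}) give $v\le C\sqrt\delta$ on $\{\rho\le6\}$. Hence no obstacle is touched.

Finally (\ref{pot}) for $v^2$ gives $\N(1_{\{\rho<5\}}|\nabla v|^2)\le C\delta$ on $\{\rho\le4\}$. Together with the previous bounds, $\N E\le C\delta$ there. The estimate of $\gamma$ follows from (\ref{comp}), from the bound on $u$, and from the fact that $\mu=E$ on $\{\rho\le9\}$ by Lemma \ref{BB} and (\ref{kato}).
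\end{proof}

We now show that the penalty is exact.

\begin{lem}\label{exact}
We have $|B-1|\le C\sqrt\delta$ everywhere. Hence $\mu=E$, and (\ref{e1})--(\ref{e5}) hold with smooth functions in $\Pi$.
\end{lem}

\begin{proof}
\emph{Step 1: regularity.} Let $D'\subset D\subset D_x$ be concentric discs of radii $r$ and $2r$, with $\rho(x)\ge1$. Test (\ref{e2}) with $\zeta^2(y-\bar y)$, where $\zeta$ is a cutoff and $\bar y=\fint_Dy$. Use H\"older's inequality and
$$
\Big(\fint_D|y-\bar y|^4\Big)^{1/4}\le Cr\Big(\fint_D|\nabla y|^{4/3}\Big)^{3/4}.
$$
By Trudinger's inequality the factors $V_2^{\pm1/2}$ cancel, at the cost of raising the exponent $\frac43$ to $\frac32$. Since $2V_2^{1/2}PF\le E_0$, the result is
\begin{equation}\label{gehring}
\fint_{D'}k\le C\Big(\fint_Dk^{3/4}\Big)^{4/3}+Cr^2\Big(\fint_DE_0^{3/2}\Big)^{4/3}.
\end{equation}
Gehring's lemma gives $k\in L^{1+\eps}_{loc}$. So $u$ is H\"older continuous by (\ref{e4}), then $y$ is $C^1$ by (\ref{e2}), and finally $u,y\in W^{2,40}_{loc}$. The same argument works, with local constants, everywhere in $\Pi$.

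\emph{Step 2: a Pohozaev identity.} Fix $x_0$ with $\rho(x_0)\ge4$. Rescale lengths so that $\rho(x_0)=1$. This changes the constant in $V_1$, which plays no role below, and it decreases $\int E$ and $\|\mu\|$. Put $D=D_{x_0}$ and $b=\rho(B-1)$, and let $\bar b(r)$ be the mean of $b$ on the circle of radius $r$ about $x_0$. The integral representations of $B$ and $\gamma$ give
\begin{equation}\label{small}
\iint_D(|b|+|\Delta b|)+|\bar b(\tfrac14)|\le C\delta,\qquad \iint_D(|\gamma|+|\Delta\gamma|)\le C\sqrt\delta .
\end{equation}
Also $|b|\le1$ in $D$, so $\nabla B$ is bounded in $L^2$ on the disc of radius $\frac14$.

Let $\lambda(x)=\log^+\big(1/(4|x-x_0|)\big)$ and $\xi=\lambda\,(x-x_0)$, so that $\nabla\xi=\lambda\,\mathrm{Id}+O(1)$. Consider the Lagrangian
$$
\mathcal L=\rho B(|\nabla u|^2+|\nabla f|^2)-\frac{\rho^3e^{4u}}{4B}|\nabla y|^2+\mathcal U,\qquad
\mathcal U=\rho\,\ell^2e^{2\gamma}f^2\Big(BV-\frac{y^2}B\Big),
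$$
in which $\rho,B,\gamma$ are regarded as coefficients. Its Euler--Lagrange expressions for $f$ and $y$ vanish, and the one for $u$ equals $2B_\rho$. Moreover
$$
\partial_B\mathcal L=\rho E,\qquad \partial_\gamma\mathcal L=2\mathcal U=-\Delta b,\qquad |\partial_\rho\mathcal L|\le CE .
$$
Multiply the three expressions by $\xi\cdot\nabla f$, $\xi\cdot\nabla y$, $\xi\cdot\nabla u$ and integrate by parts. This is allowed by Step 1, since $\gamma\in W^{1,3/2}$ and $e^{2\gamma}\in L^{50}$. The terms with $\lambda\,\mathrm{Id}$ which are quadratic in the gradients cancel, and we get
$$
\iint\big(2\lambda\,\mathcal U+2\mathcal U\,\xi\cdot\nabla\gamma+\rho E\,\xi\cdot\nabla B\big)=O(\sqrt\delta).
$$
The $C^1$ function $B$ has zero gradient where $|B-1|=\frac12$. So by Lemma \ref{BB} we may replace $E$ in the last term by $\mu$, that is by $-\Delta\gamma-2u_\rho/\rho$. As $\rho\nabla B=\nabla b+O(1)$,
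\begin{equation}\label{poh}
\iint\lambda\,\Delta b+\iint\big(\Delta b\ \xi\cdot\nabla\gamma+\Delta\gamma\ \xi\cdot\nabla b\big)=O(\sqrt\delta).
\end{equation}

The first integral is $2\pi(\bar b(\frac14)-b(x_0))$. For the second we use the symmetrization familiar from vortex dynamics \cite{De}. Write $b$ and $\gamma$ as the logarithmic potentials of $1_D\Delta b$ and $1_D\Delta\gamma$ plus harmonic functions. By (\ref{small}) the harmonic parts contribute $O(\delta^{3/2})$. What remains is the integral against $\frac1{2\pi}\Delta b(x)\Delta\gamma(x')$ of
$$
\frac{(\xi(x)-\xi(x'))\cdot(x-x')}{|x-x'|^2}=\min(\lambda(x),\lambda(x'))+O(1).
$$
This equality follows from $r'\log(r/r')\le r-r'$ for $r'\le r$. For every $t\ge0$,
$$
\iint\min(\lambda,t)\,\Delta b=2\pi\big(\bar b(\tfrac14)-\bar b(\tfrac14e^{-t})\big)=O(1).
$$
So by (\ref{small}) the second integral in (\ref{poh}) is $O(\sqrt\delta)$, and $|b(x_0)|\le C\sqrt\delta$.

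By Lemma \ref{BB}, $\mu=E$. Thus (\ref{e1}) holds, and Schauder estimates give smoothness in $\Pi$.
\end{proof}

\begin{lem}\label{reg}
The fields (\ref{ansatz}), with $m=\ell\delta$ and $\omega=\ell\Omega$, form a boson star, and
\begin{equation}\label{smarr}
I=8\pi M=2\int B(2k+2P^2-V_1F^2).
\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: first estimates at the axis.} The function $\Phi_0=fe^{i\ell\varphi}$ belongs to $H^1_{loc}(\R^3)$. By (\ref{e5}),
\begin{equation}\label{cart}
\dv\Big(B\big[\mathrm{Id}+(e^{2q}-1)e_\varphi\otimes e_\varphi\big]\nabla\Phi_0\Big)=\ell^2e^{2\gamma}(BV_1-y^2/B)\Phi_0 .
\end{equation}
On $\{\rho<4\}$ the matrix is within $C\sqrt\delta$ of the identity. By Meyers' theorem $\nabla\Phi_0\in L^{100}_{loc}$, so $E_0\in L^{50}_{loc}$. Then (\ref{e3}) gives $B\in W^{2,50}_{loc}(\R^4)\subset C^{1,9/10}$. Meyers' theorem in $\R^5$, applied to (\ref{e2}), gives $k\in L^{50}_{loc}(\R^3)$. By (\ref{lapse}) and (\ref{e2}), $u$ and $y$ are $C^{1,1/2}$.

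The function $q=\G E+Tu-2u$ vanishes on the axis and solves
\begin{equation}\label{q}
-\Delta q=E+2\Delta_3u .
\end{equation}
By (\ref{e4}) and $|B_\rho|/\rho\le C\rho^{-1/10}$, the right side is in $L^4_{loc}(\overline\Pi)$. So $q$ is $C^{1,1/2}$ up to the axis. The matrix in (\ref{cart}) is then Lipschitz. Hence $\Phi_0\in C^{1,1/2}$, and $B,u,y\in C^{2,1/2}$. These estimates are uniform in $z$.

\emph{Step 2: decay of the matter.} We claim that $u\to0$ and $B\to1$ at infinity. For $\rho\le3$ this follows from Step 1, since $u\in L^6$ and $E\in L^1$. Let $x\to\infty$ with $\rho=\rho(x)\ge3$, and rescale $D_x$ to unit size. The rescaled source $\rho^2E_0$ has $L^1$ norm $o(1/\rho)$. Its $L^8$ norm is $o(\rho)$, by $E_0\le Ce^{2\gamma}f^2$, (\ref{exp}) and Sobolev's inequality for $f$. By interpolation it tends to $0$ in $L^{7/4}$. By (\ref{gehring}), $\rho^2k\to0$ in $L^{1+\eps}_{loc}$. Now (\ref{e3}) and (\ref{e4}) prove the claim, and show that $\rho^2|\nabla u|^2\to0$ in $L^{1+\eps}_{loc}$.

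Since $y\le\Omega<\delta$, outside a compact set we have $P^2\le(1-c)VF^2$. There also $VF^2\ge cf^2$, because $\gamma\ge Tu\ge-C$. Identity (\ref{agmon}) with truncated exponential weights gives
$$
\int e^{c|x|}(f^2+|\nabla f|^2)<\infty .
$$
The local estimates for (\ref{e5}) and (\ref{cart}) lose at most powers of $\rho$. So $\Phi_0$ and $\nabla\Phi_0$ decay exponentially. It follows that $\gamma=\G E+Tu$ is bounded, and that $E_0$ decays exponentially in H\"older norm.

\emph{Step 3: decay of the metric.} By (\ref{e3}), $B-1=O(|x|^{-2})$. Equation (\ref{e2}) is now uniformly elliptic in $\R^5$, so the Green function bound gives $w=O(|x|^{-3})$. Meyers' estimate on balls of radius $|x|/2$ shows that the $L^{50}$ averages of $k$ there are $O(|x|^{-6})$. So (\ref{lapse}) gives $v=O(|x|^{-1})$. Scaled Schauder estimates give the corresponding decay for two derivatives. In particular $\Delta_3u=O(|x|^{-4})$, and $u=M/|x|+o(1/|x|)$ for some constant $M$. The bounded function $q$ is the Green potential of the right side of (\ref{q}), which is $O(|x|^{-4})$. Hence $\nabla q\to0$.

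\emph{Step 4: the remaining Einstein equations.} By (\ref{hopf}), the holomorphic function $\CC$ is continuous on $\overline\Pi$ and tends to $0$ at infinity. On the axis it equals $-2Bq_\rho$, which is real. By the maximum principle $\mathrm{Im}\,\CC=0$, and so $\CC=0$. Thus (\ref{ekg}) holds off the axis. Moreover $q_\rho=0$ on the axis, and (\ref{hopf}) gives $\nabla q=O(\rho|x|^{-4})$ and $q=O(\rho^2|x|^{-4})$.

Since $q=q_\rho=0$ on the axis, the even extension of $q$ solves (\ref{q}) across it. Suppose that $\Phi_0$ and the even functions $B,u,y,q$ are $C^{n,1/2}$, with $n\ge1$. Then $E$ is $C^{n-1,1/2}$. Equations (\ref{e3}), (\ref{lapse}), (\ref{e2}) and (\ref{q}) show in turn that $B$, $u$, $y$ and $q$ are $C^{n+1,1/2}$. So is the matrix in (\ref{cart}), because $q$ is even and vanishes on the axis. Hence so is $\Phi_0$. By induction $g$ and $\Phi$ are smooth on $\R\times\R^3$. The same induction, with scaled estimates, gives the decay of all derivatives. The constant $M$ is the ADM mass.

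Finally we integrate (\ref{q}) and (\ref{lapse}) over $\R^3$. Since $\iint\rho\,\Delta q=0$, the first gives Brill's formula $\int E=8\pi M$. The second gives the other equality in (\ref{smarr}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Let $\delta_0$ be so small that all the lemmas hold, and put $c_0=\delta_0^2/8\pi$. The star of Lemma \ref{reg} has $8\pi\ell N=1$ and $m=\ell\delta$. Hence
\begin{equation}\label{dict}
\frac{m^2N}{\ell}=\frac{\delta^2}{8\pi},\qquad \frac{M}{mN}=\frac I\delta,\qquad\frac\omega m=\frac\Omega\delta,\qquad mM=\frac{\ell\delta I}{8\pi}.
\end{equation}
A homothety gives $m$ any prescribed value and does not change these four quantities. The inequalities of the theorem are $0<\Omega<I<\delta$.
\end{proof}

\section{Application to strongly relativistic stars}\label{s5}

Because $c_0$ does not depend on $\ell$, Theorem \ref{t2} contains solutions which are far from Newtonian.

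\begin{thm}\label{t3}
Fix $m>0$ and $c_1\in(0,c_0]$. For each $\ell$ consider a star of Theorem \ref{t2} with $N=c_1\ell/m^2$. Then, as $\ell\to\infty$,
$$
M\to\infty,\qquad \frac{M}{mN}\to0,\qquad \omega\to0,\qquad \min Be^{-u}\to0 .
$$
For all large $\ell$ the star has a non-empty ergoregion.
\end{thm}

In this section $\delta$ is fixed, and we return to the normalization $Q=1$. The test configuration in the next lemma is a thin ring, as suggested by the numerical study of fluid rings in \cite{AKM}.

\begin{lem}\label{ring}
We have $I\ge c\min(\delta,\ell^{-3/7})$, and $I\to0$ as $\ell\to\infty$.
\end{lem}

\begin{proof}
For a minimizer, (\ref{shallow}) and (\ref{deep}) with $\eta=1$ give
$$
1=\int2PF\le CI/\delta+C\ell I^{7/3}.
$$
This is the lower bound.

For the upper bound let $R\ge4$ and $L\ge1$, and use polar coordinates $(r,\vartheta)$ about $(R,0)\in\Pi$. Put
$$
s=\log^+\frac R{2r},\qquad r_0=\frac R2e^{-L},\qquad u=\frac12\log\Big(1+\frac{\min(s,L)}{R^2}\Big),\qquad
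Z=\frac{\chi_1(r/r_0)\chi_2(\vartheta)}{\rho\,r}\,e_r .
$$
Here $\chi_1$ increases from $0$ to $1$ on $[\frac12,1]$, and $\chi_2$ is supported in the sector $|\vartheta|<\pi/4$, which points away from the axis. We take $\chi_1'$ and $\chi_2$ to be squares of smooth functions, normalized so that $\int\dv Z=1$. Then
$$
\int(|\nabla u|^2+k)\le\frac{C}{R^3}+CR\int_0^\infty\frac{ds}{(R^2+s)^2}\le\frac CR .
$$
Define $F,P\ge0$ by $P=\sqrt VF$ and $2PF=\dv Z$. They are smooth and supported in $\{r\le r_0\}$, so
$$
\int E_0=\int\sqrt V\dv Z\le2(1+L/R^2)^{-1/2}.
$$
As in Lemma \ref{bind}, let $\mu=|\nabla u|^2+k+E_0$ and $f=e^{-\gamma}F/\ell$. Neither $\gamma$ nor $F$ depends on $\ell$, so $\int|\nabla f|^2\to0$. Hence
$$
\limsup_{\ell\to\infty}I\le C/R+2(1+L/R^2)^{-1/2}.
$$
Let $L\to\infty$ and then $R\to\infty$.
\end{proof}

\begin{lem}\label{ergo}
We have $\min Be^{-u}<\Omega/\delta$. If $\Omega/\delta$ is smaller than an absolute constant, then $g(\partial_t,\partial_t)>0$ somewhere.
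\end{lem}

\begin{proof}
Integrating (\ref{f2}) we find a point where $P^2>VF^2$. There $\Omega/B\ge y/B>\delta e^{-u}$, which is the first claim.

Multiply (\ref{e3}) by $B-1$ and integrate over $\R^3$. The term $B_\rho/\rho$ gives a non-negative contribution on the axis, so $\int|\nabla B|^2\le CI$. The function $\chi=(u-1)_+$ is supported in $\{\rho\ge6\}$, and $\|\chi\|_2\le\|u\|_6^3\le CI^{3/2}$. Testing first (\ref{e4}) and then (\ref{lapse}) with $\chi$, we get $\int E_0\chi\le CI$.

Let $n\ge1$. The set $\{u>n+1\}$ contributes at most $CI/n$ to $\int E_0$. On its complement $P\le2\Omega F\le Ce^n(\Omega/\delta)\sqrt VF$. So, if $e^n\Omega/\delta\le1/n$,
\begin{equation}\label{light}
\int\big(P^2+\sqrt V\,PF\big)\le CI/n .
\end{equation}
Suppose that $g(\partial_t,\partial_t)\le0$ everywhere, that is $w\le B\sqrt{V_2}$. By (\ref{omega}) and (\ref{light}),
$$
\int Bk=\int wPF\le CI/n .
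$$
Then (\ref{smarr}) gives $I\le CI/n$, which is false for $n$ larger than an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
By Lemma \ref{ring} and (\ref{dict}) we have $mM\ge c\,\delta\,\ell^{4/7}$ for large $\ell$, and
$$
\frac\omega m<\frac M{mN}=\frac I\delta\to0 .
$$
The remaining statements follow from Lemma \ref{ergo}.
\end{proof}

\end{document}
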